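\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\declaretheorem[name=Theorem]{theorem}
\declaretheorem[name=Lemma]{lemma}
\declaretheorem[name=Corollary]{corollary}
\declaretheorem[name=Definition,style=definition]{definition}
\declaretheorem[name=Remark,style=definition]{remark}

\newcommand{\bits}{\{0,1\}}
\newcommand{\IND}{\mathrm{IND}}
\newcommand{\Ddt}{\mathrm{D}^{\mathrm{dt}}}
\newcommand{\Dcc}{\mathrm{D}^{\mathrm{cc}}}
\newcommand{\UC}{\mathrm{UC}}
\newcommand{\Par}{\mathrm{Par}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mcT}{\mathcal{T}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcL}{\mathcal{L}}
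\newcommand{\mcO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title{Deterministic Lifting with a Polylogarithmic Index Gadget}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that decision tree depth lifts to deterministic communication complexity with an index gadget of polylogarithmic size. For every function or search problem $S$ on $n$ bits, and every $m\ge(\log n)^{2+\eps}$, the composition of $S$ with the $m$-bit index gadget has deterministic communication complexity $\Theta_\eps(\Ddt(S)\log m)$. The smallest index gadget previously known to work for all $S$ had size nearly linear in $n$. That bound is due to Lovett, Meka, Mertz, Pitassi and Zhang (ITCS 2022), who conjectured that polylogarithmic size suffices. We also obtain, for every $S$, a trade-off between the numbers of bits sent by the two players that is tight up to logarithmic factors. The proof is elementary and does not maintain a pseudorandom rectangle. It removes Bob's input bits from the entire protocol tree one at a time, and it controls this process with an $L^r$ potential whose exponent $r$ is slightly larger than $1$.
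\end{abstract}

\newpage

\section{Introduction}
\label{sec:intro}

We first recall the setting of query-to-communication lifting and the question about it that we study. All logarithms are base $2$.

\paragraph{Lifting.} A \emph{search problem} on $n$ bits is a relation $S\subseteq\bits^n\times\mcO$ in which every input $z$ has at least one valid output. This includes total Boolean functions. It also includes partial functions, if every output is declared valid outside the promise. We write $\Ddt(S)$ for the least depth of a decision tree that finds a valid output on every input.

A \emph{gadget} is a two-party function $g:X\times Y\to\bits$. In the lifted problem $S\circ g^n$, Alice holds $x\in X^n$, Bob holds $y\in Y^n$, and they must find an output that is valid for $(g(x_1,y_1),\dots,g(x_n,y_n))$. We write $\Dcc$ for deterministic communication complexity, with the usual convention that the transcript determines the output. The \emph{index gadget} of size $m$ is
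\[
  \IND_m:[m]\times\bits^m\to\bits,\qquad \IND_m(j,y)=y_j .
\]
Every gadget with $|X|\le m$ reduces to $\IND_m$. By simulating a decision tree, the players can always achieve
\begin{align}
  \label{eqn:trivial-upper}
  \Dcc(S\circ\IND_m^n)\le \Ddt(S)\,(\lceil\log m\rceil+1).
\end{align}
A lifting theorem says that nothing much better is possible. Its applications pay for the size of the gadget, which leads to the following question.

\paragraph{Question.} How small can $m$ be, as a function of $n$, if $\Dcc(S\circ\IND_m^n)=\Omega(\Ddt(S)\log m)$ is to hold for every $S$?

\medskip

A recent illustration of the price of large gadgets is the work of \citet{pabbaraju2026} on the Alon-Saks-Seymour problem. There, the general nondeterministic lifting theorem of \citet{glmwz2016} falls short of the optimal bound only because its gadget grows with $n$. Pabbaraju closes the gap with a constant-size gadget analyzed for one particular DNF, and asks whether small gadgets can be made to work for all functions. We study the corresponding problem for deterministic communication.

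The first answer to the question, with $m$ a large polynomial in $n$, is due to \citet{rm1999}. \citet{gpw2018} put it in general form and used it to prove nearly quadratic lower bounds for the Clique versus Independent Set problem and for the log-rank conjecture. \citet{cklm2019} and \citet{wyy2017} proved deterministic lifting for the inner product gadget on $O(\log n)$ bits, and \citet{cfkmp2021} extended this to low-discrepancy gadgets on $O(\log n)$ bits. These gadgets still have $n^{\Omega(1)}$ rows and columns. Using the robust sunflower lemma, \citet{lmmpz2022} reduced the index gadget to
\begin{align}
  \label{eqn:previous-best}
  m=n^{1+\eps},
\end{align}
or to $m=O(n\log n)$ if one only asks for the lower bound $\Omega(\Ddt(S))$. They also gave a variant for shallow decision trees, in which $m$ is polynomial in $\Ddt(S)$ and $\log n$. They conjectured that the size can be reduced to polylogarithmic in $n$. To our knowledge, their near-linear bound was the best known that applies to all $S$.

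Smaller gadgets have been available when something else is given up. Constant-size gadgets lift approximate degree \citep{sherstov2011}, block sensitivity \citep{zhang2009} and critical block sensitivity \citep{gp2018}, but these measures can be far below $\Ddt(S)$. \citet{iyer2025} handles very general gadgets for total functions, at a polynomial loss. \citet{bk2023} lift $\Ddt(S)$ with a constant-size index gadget for protocols in which Bob only sends parities. They also show that a disperser property proposed by \citet{lmmpz2022} as a route to smaller gadgets fails when $m\le\log n-\omega(1)$.

\subsection{Lifting with a Polylogarithmic Gadget}

Our main result proves the polylogarithmic bound conjectured by \citet{lmmpz2022}, for ordinary (tree-like) deterministic protocols.

\begin{restatable}[Polylogarithmic-gadget Lifting]{theorem}{Lifting}
\label{thm:lifting}
There is an absolute constant $C$ such that for every search problem $S$ on $n\ge2$ bits with $d=\Ddt(S)\ge1$, and every $m\ge2$,
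\[
  \Dcc(S\circ\IND_m^n)\ \ge\ d\cdot\log\left(\frac{m}{C\,\log(mn)\,\log(1+n/d)}\right).
\]
In particular, for every $\eps>0$, all large enough $n$ and all $m\ge(\log n)^{2+\eps}$,
\[
  \Dcc(S\circ\IND_m^n)=\Theta_\eps\bigl(\Ddt(S)\cdot\log m\bigr).
\]
\end{restatable}

This is an exponential improvement on \eqref{eqn:previous-best}. Alice now holds $O(\log\log n)$ bits per coordinate, and the gadget itself has communication complexity $O(\log\log n)$. The first bound in the theorem gives more in two regimes. If $\Ddt(S)=\Omega(n)$, then $m\ge(\log n)^{1+\eps}$ is enough. If $m=(\log n)^{\omega(1)}$, then the lower bound is $(1-o(1))\,\Ddt(S)\log m$, so even the leading constant in \eqref{eqn:trivial-upper} is correct.

We do not reach gadgets of constant size. Remark~\ref{rem:constant} explains where the argument stops.

\subsection{A Trade-off between the Two Players}

We derive Theorem~\ref{thm:lifting} from a stronger statement, which counts Alice's bits separately.

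\begin{restatable}[Asymmetric Lifting]{theorem}{Tradeoff}
\label{thm:tradeoff}
Let $S$ be a search problem on $n$ bits with $d=\Ddt(S)\ge1$. Suppose that a deterministic protocol solves $S\circ\IND_m^n$, and that on every path of the protocol tree at most $c$ bits are sent, at most $a$ of them by Alice. Then
\[
  2^{a/d}\cdot\Bigl(\frac cd+\log\bigl(8n(c+n)\bigr)\Bigr)\ \ge\ \frac{m}{3500\,\log(1+n/d)} .
\]
\end{restatable}

This is tight up to factors polylogarithmic in $mn$, for every $S$ and over the whole range of $a$ from $d$ to $d\log m$. To see this, fix an integer $0\le k\le\log m$ and split $[m]$ into $2^k$ nearly equal intervals. To simulate a query, Alice names the interval containing her pointer, Bob sends his bits in that interval, and Alice announces the relevant one. This protocol has $a/d=k+1$ and $c/d=k+1+\lceil m/2^k\rceil$. Asymmetric lifting theorems for larger gadgets were proved by \citet{cklm2018}, with applications to data structures.

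\subsection{Application: Rank and Partition Number}

Many separations in communication complexity are obtained by lifting a separation in query complexity. Theorem~\ref{thm:lifting} makes this step cheaper for all functions at once. Let $\deg(f)$ be the real degree of a Boolean function $f$, and let $\UC_1(f)$ be the least width of an unambiguous DNF for $f$. For a Boolean matrix $h$, let $\Par_1(h)$ be the least number of rectangles that partition $h^{-1}(1)$.

\begin{corollary}[Transfer of Separations]
\label{cor:transfer}
Let $f:\bits^n\to\bits$ be non-constant, with $n$ large enough. Let $m=\lceil\log^3n\rceil$ and $h=f\circ\IND_m^n$. Then $\Dcc(h)=\Theta(\Ddt(f)\log\log n)$, while
\[
  \log\rank(h)=O(\deg(f)\log\log n),\qquad \log\Par_1(h)=O(\UC_1(f)\log\log n).
\]
\end{corollary}

Thus a power-$\alpha$ separation of $\Ddt$ from $\deg$ or $\UC_1$ becomes a power-$\alpha$ separation in communication, up to a factor $(\log\log n)^{\alpha-1}$. With a polynomial-size gadget this factor is $(\log n)^{\alpha-1}$.

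\subsection{Application: Monotone Circuit Depth}

The original use of lifting was to turn a hard CNF into a hard monotone function. In this reduction the number of Alice's possible inputs to the gadget is raised to a power, so here a small index gadget matters most. For an unsatisfiable CNF $\varphi$, let $S_\varphi$ be the problem of finding a clause falsified by a given assignment. Then $\Ddt(S_\varphi)$ is the least depth of a resolution refutation of $\varphi$.

\begin{corollary}[Resolution Depth to Monotone Depth]
\label{cor:monotone}
Let $\varphi$ be an unsatisfiable $k$-CNF with $M$ clauses and $n$ variables, with $n$ large enough. There is a monotone Boolean function on at most $M\lceil\log^3n\rceil^k$ variables whose fan-in-two monotone circuits have depth $\Omega(\Ddt(S_\varphi)\log\log n)$.
\end{corollary}

For constant $k$, the number of variables is $M$ up to a polylogarithmic factor, whereas \eqref{eqn:previous-best} gives $Mn^{(1+\eps)k}$. Reductions of similar or better efficiency were known for formulas whose hardness is witnessed by critical block sensitivity or by algebraic measures \citep{gp2018,pr2017,dmnprv2020}. Corollary~\ref{cor:monotone} needs no such witness. Both corollaries follow from Theorem~\ref{thm:lifting} by standard arguments, which we give in Appendix~\ref{sec:applications}.

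\section{Overview of Techniques}
\label{sec:overview}

\paragraph{Why the usual invariant fails.} Most proofs of lifting walk down the protocol tree while maintaining a rectangle $X\times Y$ that is pseudorandom on the unqueried coordinates. Pseudorandomness is used to show that the gadget outputs on these coordinates can still take every value. For small $m$, high min-entropy on every set of coordinates does not imply this. Take $n=2m^2$ and group the coordinates into pairs. Let $X$ be the set of $x$ such that both pointers equal $1$ in \emph{some} pair. Let $Y$ be the set of $y$ such that \emph{every} pair contains a coordinate $i$ with $y_{i,1}=0$. The set $X$ has density more than $1/2$, and $Y$ conditions each pair independently on an event of probability $3/4$. So both lose at most one bit of min-entropy per coordinate on any set of coordinates. Yet the all-ones string never occurs as an output on $X\times Y$.

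\paragraph{Flows.} We do not walk down the tree. We work with all of it at once, and we look for a \emph{single} good input $x$ for Alice. Once $x$ is fixed, Bob's $mn$ bits are of two kinds. The $n$ bits $y_{i,x_i}$ are \emph{marked}: they form the input $z$ of the search problem and are chosen by an adversary. The other bits are \emph{free}, and we may set them as we like.

Each input of Bob sends a unit of flow from the root of the protocol tree. The flow follows his messages, and it is copied to both children at each node of Alice. We eliminate Bob's bits one at a time. Each step merges the two flows that correspond to the two values of one bit.

For a free bit, the merged flow may go wherever \emph{either} flow goes. For a marked bit $z_i$, it may only go where \emph{both} go, so some of it is stranded when the two flows part. We send the stranded portion through a new node that queries $z_i$, after which it follows the flow that matches the answer. When all bits are gone, one flow remains, and the queries on each of its paths certify a valid output. An adversary can therefore force all of this flow to make at least $\Ddt(S)$ queries.

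\paragraph{The potential.} We track the quantity
\[
  \Phi=\sum_{\text{leaves }\ell}\lambda^{\#\text{queries above }\ell}\cdot\E\bigl[(\text{flow at }\ell)^{1+\kappa}\bigr],
\]
where the expectation is over the remaining bits. Each bit has an \emph{energy} $\mcE$, which measures how much the two flows disagree. The main point of the proof is that this one quantity governs both kinds of step. If the bit is free, the flow spreads out and $\Phi$ drops by $\Omega(\kappa\mcE)$. If it is marked, $\Phi$ grows by $O(\lambda\mcE)$. Only one bit in each block of $m$ has to be marked, and we choose which. When $m$ is somewhat larger than $\lambda/\kappa$, the free bits pay for the marked one, and $\Phi$ barely grows.

Some care is needed because two flows can disagree at an early node and still deliver equal amounts to a given leaf. Plain averaging would then gain nothing at that leaf, although marking would create queries above it. We merge the flows by their $L^{1+\kappa}$ mean. By strict convexity, this leaves a surplus at every node where they disagree, and we pass the surplus on as a discount to \emph{all} leaves below that node.

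\paragraph{The choice of exponent.} The final flow makes at least $d=\Ddt(S)$ queries, which suggests $\Phi\ge\lambda^d$. However, the flow may be spread over about $2^c\cdot\mathrm{poly}(n,c)^d$ leaves, because a leaf records which coordinates were queried and when. This costs a factor $(2^c\,\mathrm{poly}(n,c)^d)^\kappa$, which is only $2^{O(d)}$ if $1/\kappa$ is of order $c/d+\log n$. Since $\Phi\le2^a$ at the start, we obtain $a\ge d\log\lambda-O(d)$.

Two ingredients have classical antecedents. Taking unions or intersections of two slices, one coordinate at a time, is the pattern of the inductive proof of the Sauer--Shelah lemma and of order shattering \citep{ars2002}. Iterating a two-point $L^r$ inequality over the coordinates is the pattern of the proof of hypercontractivity \citep{bonami1970}. We use neither result, and the proofs of Theorems~\ref{thm:lifting} and~\ref{thm:tradeoff} are self-contained.

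\section{Flow Trees}
\label{sec:flow-trees}

Fix $S$, $d$ and a protocol $\Pi$ with parameters $a$ and $c$ as in Theorem~\ref{thm:tradeoff}. We call the leaves of $\Pi$ \emph{transcripts}. Bob's bits are indexed by $[n]\times[m]$, and $\{i\}\times[m]$ is the $i$th \emph{block}. For a node $v$ of $\Pi$, let $Y_v$ be the set of Bob's inputs that are consistent with all of his edges on the path to $v$.

We fix parameters $\lambda>0$ and $0<\kappa\le1/2$, to be chosen in Section~\ref{sec:conclusion}, and we put
\[
  r=1+\kappa,\qquad t=\frac1{2n(c+n)} .
\]

A \emph{stage} $(V,I,x)$ consists of a set $V\subseteq[n]\times[m]$ of bits not yet eliminated, a set $I\subseteq[n]$, and pointers $x\in[m]^I$ such that $(i,x_i)\notin V$ for all $i\in I$. The bits $(i,x_i)$ are the marked bits.

\begin{definition}[Flow Tree]
\label{def:flow-tree}
A \emph{flow tree} at stage $(V,I,x)$ is a finite rooted tree with a weight function $w_v:\bits^V\to\R_{\ge0}$ at each node $v$, satisfying the following conditions.
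\begin{enumerate}
\item[(a)] \emph{Shape.} There are three kinds of internal nodes.
\begin{itemize}
\item An \emph{Alice node} is a copy of a node of $\Pi$ at which Alice speaks. It has two outgoing edges, labeled $0$ and $1$.
\item A \emph{query node} is labeled by some $i\in I$. It has two outgoing edges, labeled $z_i=0$ and $z_i=1$.
\item A \emph{choice node} has any positive number of children.
\end{itemize}
No root-to-leaf path queries an index twice, and each such path has at most $c+|I|$ choice nodes. Each leaf $\ell$ is labeled by a transcript $\tau(\ell)$. The Alice nodes on the path to $\ell$, and the edges taken at them, are the same as on the path to $\tau(\ell)$ in $\Pi$. We write $\rho_\ell$ for the partial assignment given by the query edges on the path to $\ell$, and $|\rho_\ell|$ for the number of these edges.

\item[(b)] \emph{Conservation.} The root has weight identically $1$. If $v$ is an Alice node or a query node, then $w_u=w_v$ for both children $u$. If $v$ is a choice node with set of children $\ch(v)$, then $\sum_{u\in\ch(v)}w_u=w_v$.

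\item[(c)] \emph{Soundness.} Suppose that $w_\ell(y)>0$ for a leaf $\ell$ and some $y\in\bits^V$. Then for every $z\in\bits^I$ extending $\rho_\ell$, there is $y'\in Y_{\tau(\ell)}$ that agrees with $y$ on $V$ and satisfies $y'_{i,x_i}=z_i$ for all $i\in I$.
\end{enumerate}
\end{definition}

The \emph{potential} and the \emph{leaf count} of a flow tree $\mcT$ are
\begin{align}
  \label{eqn:potential}
  \Phi(\mcT)=\sum_{\ell}\lambda^{|\rho_\ell|}\,\E_y\bigl[w_\ell(y)^r\bigr],
  \qquad
  Z(\mcT)=\sum_\ell t^{|\rho_\ell|}.
\end{align}
Here the sums are over the leaves and $y$ is uniform in $\bits^V$.

\paragraph{The initial tree.} The protocol itself is a flow tree $\mcT_0$ at the stage with $V=[n]\times[m]$ and $I=\emptyset$. Bob's nodes serve as choice nodes, and $w_v$ is the indicator function of $Y_v$. For a fixed $y$, the nodes with $y\in Y_v$ form a subtree that branches only at Alice's nodes, so this subtree has at most $2^a$ leaves. Hence
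\begin{align}
  \label{eqn:initial}
  \Phi(\mcT_0)\le2^a,\qquad Z(\mcT_0)\le2^c .
\end{align}

\paragraph{Surplus can be discarded.} When we construct new flow trees, it will suffice to check conservation in one direction. Call a system of nonnegative weight functions $W_v$ a \emph{superflow} if the root has weight $1$, if $W_u\ge W_v$ for both children $u$ of each Alice node or query node $v$, and if $\sum_{u\in\ch(v)}W_u\ge W_v$ at each choice node $v$. All inequalities are pointwise.

\begin{lemma}[Trimming]
\label{lem:trim}
For every superflow $W$ there are weights $0\le w_v\le W_v$ that satisfy conservation. If $W$ satisfies soundness, then so does $w$.
\end{lemma}
\begin{proof}
Define $w$ from the root downwards, separately for each $y$. The root gets weight $1$. Each child of an Alice node or query node $v$ gets weight $w_v$. A child $u$ of a choice node $v$ gets $w_vW_u/\sum_{u'\in\ch(v)}W_{u'}$. If this denominator is zero, then $w_v\le W_v=0$, and we give every child weight $0$. Conservation holds by construction, and $w_u\le W_u$ follows by induction. Soundness is preserved because $w_\ell(y)>0$ implies $W_\ell(y)>0$.
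\end{proof}

\section{Eliminating One Bit}
\label{sec:one-bit}

This section proves the lemma on which the whole argument rests.

\begin{lemma}[One-bit Elimination]
\label{lem:one-bit}
Let $\mcT$ be a flow tree at stage $(V,I,x)$, let $(i,j)\in V$, and put $V'=V\setminus\{(i,j)\}$. There is a number $\mcE\ge0$ for which both of the following hold.
\begin{enumerate}
\item[(a)] There is a flow tree $\mcT^{\mathrm{free}}$ at stage $(V',I,x)$ with
\[
  \Phi(\mcT^{\mathrm{free}})\le\Phi(\mcT)-\frac{\kappa}{10}\,\mcE,
  \qquad Z(\mcT^{\mathrm{free}})=Z(\mcT).
\]
\item[(b)] If $i\notin I$, extend $x$ by $x_i=j$. There is a flow tree $\mcT^{\mathrm{mark}}$ at stage $(V',I\cup\{i\},x)$ with
\[
  \Phi(\mcT^{\mathrm{mark}})\le\Phi(\mcT)+64\lambda\,\mcE,
  \qquad Z(\mcT^{\mathrm{mark}})\le\Bigl(1+\frac1n\Bigr)Z(\mcT).
\]
\end{enumerate}
\end{lemma}

We define $\mcE$ in Section~\ref{sec:energy}, and prove the two parts in Sections~\ref{sec:free} and~\ref{sec:marked}.

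\subsection{Bias and Energy}
\label{sec:energy}

Write an element of $\bits^V$ as $(y,b)$, where $y\in\bits^{V'}$ and $b$ is the value of bit $(i,j)$. Every quantity attached to a node below is a function of $y$, and we suppress this argument. For a node $v$, put $w_v^b=w_v(y,b)$ and define
\[
  \mu_v=\frac{w_v^0+w_v^1}{2},\qquad
  N_v=\left(\frac{(w_v^0)^r+(w_v^1)^r}{2}\right)^{1/r},\qquad
  \beta_v=\frac{w_v^0-w_v^1}{w_v^0+w_v^1}\in[-1,1].
\]
We call $\beta_v$ the \emph{bias} at $v$, and we set $\beta_v=0$ if $\mu_v=0$. Thus $w_v^0=\mu_v(1+\beta_v)$ and $w_v^1=\mu_v(1-\beta_v)$. The power mean inequality gives $\mu_v\le N_v$, and by definition
\begin{align}
  \label{eqn:phi-in-N}
  \Phi(\mcT)=\sum_\ell\lambda^{|\rho_\ell|}\,\E_y[N_\ell^r].
\end{align}

Let $v$ be a choice node with $\mu_v>0$, and put $q_u=\mu_u/\mu_v$ for $u\in\ch(v)$. By conservation, the $q_u$ form a probability distribution and $\sum_uq_u\beta_u=\beta_v$. Let
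\[
  \sigma_v^2=\sum_{u\in\ch(v)}q_u\beta_u^2-\beta_v^2\in[0,1]
\]
be the variance of the bias under this distribution. For every node $v$, define
\[
  \eta_v=\begin{cases}
    \sigma_v^2&\text{if $v$ is a choice node with $\mu_v>0$ and $|\beta_v|<1/2$,}\\
    0&\text{otherwise,}
  \end{cases}
  \qquad\qquad
  \pi_v=\prod_{v'\prec v}(1-\eta_{v'}),
\]
where $v'\prec v$ means that $v'$ is a strict ancestor of $v$. Then $\pi_v\in[0,1]$, the root has $\pi_v=1$, and every child $u$ of $v$ has $\pi_u=\pi_v-\eta_v\pi_v$. Summing along the path to a leaf $\ell$ gives
\begin{align}
  \label{eqn:telescope}
  \sum_{v\prec\ell}\eta_v\pi_v=1-\pi_\ell .
\end{align}
Note that $\mu$, $N$, $\beta$ and $\pi$ do not change along an edge leaving an Alice node or a query node. The \emph{energy} of the bit is
\begin{align}
  \label{eqn:energy}
  \mcE=\sum_\ell\lambda^{|\rho_\ell|}\,\E_y\bigl[N_\ell^r\,(1-\pi_\ell)\bigr].
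\end{align}

We next show that the means $N_v$ have a surplus at each choice node, in proportion to $\eta_v$.

\begin{lemma}[Surplus]
\label{lem:surplus}
At every choice node $v$,
\[
  \sum_{u\in\ch(v)}N_u\ \ge\ \Bigl(1+\frac{\kappa\,\eta_v}{8}\Bigr)N_v .
\]
\end{lemma}
\begin{proof}
We may assume that $\mu_v>0$. At every node $u$ we have $N_u=\mu_u\,\nu(\beta_u)$, where
\[
  \nu(\beta)=A(\beta)^{1/r},\qquad A(\beta)=\frac{(1+\beta)^r+(1-\beta)^r}{2}\in[1,2^\kappa].
\]
For $|\beta|<1$, write $p=1+\beta$ and $s=1-\beta$. Differentiating twice gives
\begin{align*}
  \nu''(\beta)
  &=\frac\kappa4\,A(\beta)^{1/r-2}\Bigl[(p^{\kappa+1}+s^{\kappa+1})(p^{\kappa-1}+s^{\kappa-1})-(p^\kappa-s^\kappa)^2\Bigr]\\
  &=\frac\kappa4\,A(\beta)^{1/r-2}\,(ps)^{\kappa-1}(p+s)^2
  \ =\ \kappa\,A(\beta)^{1/r-2}\,(1-\beta^2)^{\kappa-1}.
\end{align*}
Since $\kappa\le1/2$, we have $A(\beta)^{1/r-2}\ge2^{-2\kappa}\ge1/2$ and $(1-\beta^2)^{\kappa-1}\ge1$. So $\nu''\ge\kappa/2$, and the continuous function $\nu(\beta)-\kappa\beta^2/4$ is convex on $[-1,1]$. By Jensen's inequality,
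\[
  \sum_{u\in\ch(v)}N_u=\mu_v\sum_{u\in\ch(v)}q_u\,\nu(\beta_u)\ \ge\ \mu_v\Bigl(\nu(\beta_v)+\frac{\kappa\,\sigma_v^2}{4}\Bigr).
\]
The lemma follows because $\nu(\beta_v)\le2$ and $\sigma_v^2\ge\eta_v$.
\end{proof}

\subsection{Eliminating a Free Bit}
\label{sec:free}

\begin{proof}[Proof of Lemma~\ref{lem:one-bit}(a)]
We keep the tree and its labels, so the shape condition holds and $Z$ is unchanged. Let $\theta=\kappa/10$, and give each node the weight
\[
  W_v=\gamma_vN_v,\qquad\text{where }\gamma_v=1-\theta(1-\pi_v)\in[1-\theta,1].
\]

\paragraph{The weights form a superflow.} The root has weight $1$, and weights do not change along edges leaving Alice nodes or query nodes. Let $v$ be a choice node. Each child $u$ has $\gamma_u=\gamma_v-\theta\eta_v\pi_v\ge\gamma_v-\theta\eta_v$. By Lemma~\ref{lem:surplus},
\[
  \sum_{u\in\ch(v)}W_u
  \ \ge\ (\gamma_v-\theta\eta_v)\Bigl(1+\frac{\kappa\eta_v}{8}\Bigr)N_v
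  \ =\ W_v+\eta_vN_v\Bigl(\frac\kappa8(\gamma_v-\theta\eta_v)-\theta\Bigr).
\]
The last bracket is positive, since $\gamma_v-\theta\eta_v\ge1-2\theta\ge0.9$ and $0.9\kappa/8>\kappa/10$.

\paragraph{Soundness.} If $W_\ell(y)>0$, then $w_\ell(y,b)>0$ for some $b$. Soundness of $\mcT$ at $(y,b)$ supplies the required inputs $y'$.

\paragraph{The potential.} Let $\mcT^{\mathrm{free}}$ be obtained from $W$ by Lemma~\ref{lem:trim}. Since $\gamma_\ell\le1$, each leaf satisfies
\[
  W_\ell^r\le\gamma_\ell N_\ell^r=N_\ell^r-\theta N_\ell^r(1-\pi_\ell).
\]
Multiply by $\lambda^{|\rho_\ell|}$, average over $y$ and sum over $\ell$. By \eqref{eqn:phi-in-N} and \eqref{eqn:energy}, this gives $\Phi(\mcT^{\mathrm{free}})\le\Phi(\mcT)-\theta\mcE$.
\end{proof}

\subsection{Eliminating a Marked Bit}
\label{sec:marked}

\begin{proof}[Proof of Lemma~\ref{lem:one-bit}(b)]
We start from $\mcT$, whose nodes we now call \emph{main} nodes. To each main choice node $v$ we add one more child $\hat v$, a query node labeled $i$. Below the edge $z_i=b$ of $\hat v$ we attach a copy of the subtree of $\mcT$ rooted at $v$, including $v$ itself. These copies are taken from the original tree $\mcT$, so they contain none of the new query nodes. We write $u^{v,b}$ for the copy of a node $u$ in this subtree. A copied leaf keeps its transcript.

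Every path in the new tree queries $i$ at most once. A path that does so at $\hat v$ follows a path of $\mcT$, except that it passes through the choice node $v$, then $\hat v$, and then a copy of $v$. It therefore has one more choice node than before and the same Alice edges. So the shape condition holds.

Let $\psi(\beta)=\max\{0,1-4\beta^2\}$. We assign the following weights:
\begin{align*}
  W_v&=\pi_v\,\mu_v\,\psi(\beta_v)&&\text{at a main node $v$,}\\
  W_{\hat v}&=5\,\eta_v\pi_v\,\mu_v&&\text{at a new query node $\hat v$,}\\
  W_{u^{v,b}}&=10\,\eta_v\pi_v\,w_u^b&&\text{at a copied node $u^{v,b}$.}
\end{align*}

\paragraph{The weights form a superflow.} The root has weight $1$, and weights do not change along edges leaving main Alice nodes or main query nodes. Inside a copied subtree, the weights for each fixed $y$ are a constant multiple of the old weights at $(y,b)$, so they are conserved.

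Consider a new query node $\hat v$. If $\eta_v=0$, its weight is zero. Otherwise $|\beta_v|<1/2$, so $w_v^b\ge\mu_v/2$ for both values of $b$. In either case $W_{v^{v,b}}\ge W_{\hat v}$.

Finally, consider a main choice node $v$. If $\mu_v=0$ or $|\beta_v|\ge1/2$, then $W_v=0$ and there is nothing to check. Otherwise $\eta_v=\sigma_v^2$, and
\[
  \sum_{u}q_u\,\psi(\beta_u)\ \ge\ 1-4\sum_uq_u\beta_u^2\ =\ \psi(\beta_v)-4\eta_v ,
\]
where $u$ ranges over the original children of $v$. Using $\psi(\beta_v)\le1$, we get
\[
  \sum_uW_u\ \ge\ \pi_v\mu_v\,(1-\eta_v)\bigl(\psi(\beta_v)-4\eta_v\bigr)
  \ \ge\ \pi_v\mu_v\bigl(\psi(\beta_v)-5\eta_v\bigr)
  \ =\ W_v-W_{\hat v}.
\]
So the children of $v$, including $\hat v$, have total weight at least $W_v$.

\paragraph{Soundness.} Take a leaf of the new tree with positive weight at $y$, and let $z\in\bits^{I\cup\{i\}}$ extend its partial assignment. If it is a main leaf $\ell$, then $\mu_\ell>0$ and $|\beta_\ell|<1/2$, so both $w_\ell^0$ and $w_\ell^1$ are positive. If it is a copy $\ell^{v,b}$, then $z_i=b$ and $w_\ell^b>0$. In both cases $w_\ell(y,z_i)>0$. Soundness of $\mcT$ at $(y,z_i)$, applied to the restriction of $z$ to $I$, gives an input $y'\in Y_{\tau(\ell)}$. This input agrees with $y$ on $V'$, matches $z$ at the old marked bits, and has $y'_{i,j}=z_i$, as required.

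\paragraph{The potential.} Let $\mcT^{\mathrm{mark}}$ be obtained from $W$ by Lemma~\ref{lem:trim}. A main leaf has $W_\ell\le\mu_\ell\le N_\ell$. By \eqref{eqn:phi-in-N}, the main leaves contribute at most $\Phi(\mcT)$ to the potential.

Each copy of a leaf $\ell$ has $|\rho_\ell|+1$ queries above it. Since $\eta_v\pi_v\le1$ and $1\le r\le3/2$, equation \eqref{eqn:telescope} gives
\[
  \sum_{v,b}\bigl(W_{\ell^{v,b}}\bigr)^r
  \ \le\ 10^r\Bigl(\sum_{v\prec\ell}\eta_v\pi_v\Bigr)\bigl((w_\ell^0)^r+(w_\ell^1)^r\bigr)
  \ =\ 2\cdot10^r\,(1-\pi_\ell)N_\ell^r
  \ \le\ 64\,(1-\pi_\ell)N_\ell^r .
\]
Here the first sum is over the choice nodes $v\prec\ell$ of $\mcT$ and $b\in\bits$. By \eqref{eqn:energy}, all copied leaves together contribute at most $64\lambda\mcE$.

\paragraph{The leaf count.} A leaf $\ell$ of $\mcT$ has at most $c+n$ choice nodes above it. It therefore has at most $2(c+n)$ copies, each of which contributes $t^{|\rho_\ell|+1}$ to the leaf count. Hence
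\[
  Z(\mcT^{\mathrm{mark}})\le\bigl(1+2(c+n)t\bigr)Z(\mcT)=\Bigl(1+\frac1n\Bigr)Z(\mcT).\qedhere
\]
\end{proof}

\section{Proof of the Lifting Theorems}
\label{sec:lifting}

\subsection{Choosing Alice's Pointers}

We eliminate the blocks one after another, marking exactly one bit in each. The next lemma shows that this bit can be chosen so that the potential hardly increases.

\begin{lemma}[Eliminating a Block]
\label{lem:block}
Let $K=640\lambda/\kappa$ and $\delta>0$, and suppose that $K\ge1$ and $m\ge K\log(1+1/\delta)$. Let $\mcT$ be a flow tree at a stage $(V,I,x)$ such that $V$ contains the whole block $B=\{i\}\times[m]$. Then for some choice of $x_i\in[m]$ there is a flow tree $\mcT'$ at stage $(V\setminus B,I\cup\{i\},x)$ with
\[
  \Phi(\mcT')\le(1+\delta)\,\Phi(\mcT),\qquad Z(\mcT')\le\Bigl(1+\frac1n\Bigr)Z(\mcT).
\]
\end{lemma}
\begin{proof}
Note that $i\notin I$, since $B\subseteq V$. As a trial, eliminate the bits $(i,1),\dots,(i,m)$ in order, treating all of them as free. Let $\Phi_j$ be the potential after $j$ steps, so that $\Phi(\mcT)=\Phi_0\ge\Phi_1\ge\dots\ge\Phi_m\ge0$. By Lemma~\ref{lem:one-bit}(a), the energy in step $j$ is at most $(10/\kappa)(\Phi_{j-1}-\Phi_j)$. By Lemma~\ref{lem:one-bit}(b), marking the bit in step $j$ would instead have produced a potential of at most
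\[
  \Phi_{j-1}+K(\Phi_{j-1}-\Phi_j).
\]

We claim that this is at most $(1+\delta)\Phi_0$ for some $j$. Suppose not, and let $\Delta_j=(1+\delta)\Phi_0-\Phi_j$. Then $K(\Delta_j-\Delta_{j-1})>\Delta_{j-1}$ for all $j\in[m]$. Since $\Delta_0=\delta\Phi_0$, and since $(1+1/K)^K\ge2$ for $K\ge1$,
\[
  \Delta_m>\Bigl(1+\frac1K\Bigr)^m\delta\Phi_0\ \ge\ 2^{m/K}\,\delta\Phi_0\ \ge\ (1+\delta)\Phi_0 .
\]
This says that $\Phi_m<0$, a contradiction.

Take such a $j$ and set $x_i=j$. Eliminate the first $j-1$ bits as in the trial, mark bit $(i,j)$, and eliminate the remaining bits of the block as free bits. These last steps do not increase $\Phi$, and only the marked step changes $Z$.
\end{proof}

\subsection{The Final Tree Has Large Potential}

Once every bit has been eliminated, the weights are plain numbers and $x$ is a complete input for Alice. This is the only place where we use the correctness of $\Pi$ and the hardness of $S$.

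\begin{lemma}[Adversary Bound]
\label{lem:adversary}
Let $\mcT$ be a flow tree at a stage $(\emptyset,[n],x)$. If $\Lambda:=\lambda t^\kappa$ is at least $1$, then
\[
  \Phi(\mcT)\ge\Lambda^d\,Z(\mcT)^{-\kappa}.
\]
\end{lemma}
\begin{proof}
For a partial assignment $\rho$, let $D(\rho)$ be the least depth of a decision tree that solves $S$ on all inputs extending $\rho$. The empty assignment has $D(\rho)=d$. For every $\rho$ and every index $i$ not set by $\rho$, at least one of the two answers $z_i=b$ lowers $D$ by at most $1$, since otherwise querying $i$ first would give a shallower tree. Fix such an answer for each pair $(\rho,i)$, and call it the adversary's answer.

Prune $\mcT$ from the root downwards as follows. At an Alice node, keep only the edge that Alice takes on input $x$. At a query node, keep only the adversary's answer, given the answers above that node. At a choice node, keep all children. Let $\mcL$ be the set of surviving leaves of positive weight. By conservation,
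\[
  \sum_{\ell\in\mcL}w_\ell=1 .
\]

Let $\ell\in\mcL$, and let $z\in\bits^n$ extend $\rho_\ell$. By soundness, there is $y'\in Y_{\tau(\ell)}$ with $y'_{i,x_i}=z_i$ for all $i$. By the shape condition and the pruning rule, $x$ is consistent with Alice's edges on the path to $\tau(\ell)$. So $\Pi$ reaches $\tau(\ell)$ on input $(x,y')$, and the output at $\tau(\ell)$ is valid for $z$. As this one output is valid for every such $z$, we have $D(\rho_\ell)=0$. Each of the adversary's answers lowered $D$ by at most $1$, so $|\rho_\ell|\ge d$.

Now apply Jensen's inequality to the convex function $s\mapsto s^{-\kappa}$ and the distribution $(w_\ell)_{\ell\in\mcL}$:
\[
  \Phi(\mcT)\ \ge\ \sum_{\ell\in\mcL}\lambda^{|\rho_\ell|}w_\ell^{1+\kappa}
  \ =\ \sum_{\ell\in\mcL}w_\ell\,\Lambda^{|\rho_\ell|}\left(\frac{t^{|\rho_\ell|}}{w_\ell}\right)^{-\kappa}
  \ \ge\ \Lambda^d\Bigl(\sum_{\ell\in\mcL}t^{|\rho_\ell|}\Bigr)^{-\kappa}
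  \ \ge\ \Lambda^dZ(\mcT)^{-\kappa}.\qedhere
\]
\end{proof}

\subsection{Concluding by Setting the Parameters}
\label{sec:conclusion}

We can now prove the two theorems, which we restate for convenience.

\Tradeoff*
\begin{proof}
Set
\[
  H=\frac cd+\log\bigl(8n(c+n)\bigr)=\frac cd+\log\frac4t,\qquad
  K=\frac{m}{\log(1+n/d)},\qquad
  \kappa=\frac1H,\qquad
  \lambda=\frac{\kappa K}{640}.
\]
We have $H\ge3$, so $\kappa\le1/2$ as required. The claim is that $2^{a/d}H\ge K/3500$. This is immediate if $K<1$, so assume that $K\ge1$.

Start from $\mcT_0$ and apply Lemma~\ref{lem:block} with $\delta=d/n$ to each of the $n$ blocks. By \eqref{eqn:initial}, the result is a flow tree $\mcT$ at a stage $(\emptyset,[n],x)$ with
\[
  \Phi(\mcT)\le\Bigl(1+\frac dn\Bigr)^n2^a\le e^d\,2^a,\qquad
  Z(\mcT)\le\Bigl(1+\frac1n\Bigr)^n2^c\le e\,2^c .
\]
It follows that
\[
  (\lambda t^\kappa)^d\le e^d\,2^a\,(e\,2^c)^\kappa .
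\]
Indeed, this is Lemma~\ref{lem:adversary} if $\lambda t^\kappa\ge1$, and otherwise the left side is below $1$ and the right side is not. Rearranging, and using $e\le4^d$ and the definition of $H$,
\[
  \lambda^d\ \le\ e^d\,2^a\,\bigl(2^c\,(4/t)^d\bigr)^\kappa\ =\ e^d\,2^a\,2^{\kappa dH}\ =\ (2e)^d\,2^a .
\]
Therefore $2^{a/d}\ge\lambda/(2e)=K/(1280\,eH)$. Since $1280\,e<3500$, the claim follows.
\end{proof}

\Lifting*
\begin{proof}
Apply Theorem~\ref{thm:tradeoff} to an optimal protocol, with $a=c=\Dcc(S\circ\IND_m^n)$. By \eqref{eqn:trivial-upper} and $d\le n$, we have $c/d\le\log m+2$ and $c+n\le n(\log m+3)\le2mn$. Hence
\[
  \frac cd+\log\bigl(8n(c+n)\bigr)\le2\log(mn)+6\le8\log(mn).
\]
Taking logarithms in Theorem~\ref{thm:tradeoff} gives the first bound, with $C=28000$.

For the second, let $s=m^{1/(2+\eps)}$, so that $s\ge\log n$. Then $\log(1+n/d)\le2s$ and $\log(mn)\le(3+\eps)s$. The first bound becomes
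\[
  \Dcc(S\circ\IND_m^n)\ \ge\ d\left(\frac{\eps}{2+\eps}\,\log m-\log\bigl(2C(3+\eps)\bigr)\right).
\]
This is $\Omega_\eps(d\log m)$ once $n$, and hence $m$, is large enough in terms of $\eps$. The matching upper bound is \eqref{eqn:trivial-upper}.
\end{proof}

\begin{remark}[Towards Constant Size]
\label{rem:constant}
Our argument gives nothing when $m$ is a constant, and we leave that case open. The two logarithms in Theorem~\ref{thm:lifting} have different origins. The factor $\log(1+n/d)$ comes from Lemma~\ref{lem:block}, and it disappears when $d=\Omega(n)$. The factor $\log(mn)$ comes from the leaf count. Each query records a coordinate and a time, and this record may itself depend on bits that are marked later, which causes further queries. To use a constant-size gadget in this framework, one would need to merge or discard such records so that each query carries only $O(1)$ bits of information on average. We also make no claim about dag-like or randomized protocols.
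\end{remark}

\begin{thebibliography}{99}

\bibitem[Anstee et~al.(2002)]{ars2002}
R.~P. Anstee, L.~R\'onyai, and A.~Sali.
\newblock Shattering news.
\newblock \emph{Graphs and Combinatorics}, 18(1), 2002.

\bibitem[Beame and Koroth(2023)]{bk2023}
P.~Beame and S.~Koroth.
\newblock On disperser/lifting properties of the Index and Inner-Product functions.
\newblock In \emph{ITCS}, 2023. arXiv:2211.17211.

\bibitem[Bonami(1970)]{bonami1970}
A.~Bonami.
\newblock \'Etude des coefficients de Fourier des fonctions de $L^p(G)$.
\newblock \emph{Annales de l'Institut Fourier}, 20(2), 1970.

\bibitem[Chattopadhyay et~al.(2018)]{cklm2018}
A.~Chattopadhyay, M.~Kouck\'y, B.~Loff, and S.~Mukhopadhyay.
\newblock Simulation beats richness: new data-structure lower bounds.
\newblock In \emph{STOC}, 2018.

\bibitem[Chattopadhyay et~al.(2019)]{cklm2019}
A.~Chattopadhyay, M.~Kouck\'y, B.~Loff, and S.~Mukhopadhyay.
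\newblock Simulation theorems via pseudo-random properties.
\newblock \emph{Computational Complexity}, 28, 2019.

\bibitem[Chattopadhyay et~al.(2021)]{cfkmp2021}
A.~Chattopadhyay, Y.~Filmus, S.~Koroth, O.~Meir, and T.~Pitassi.
\newblock Query-to-communication lifting using low-discrepancy gadgets.
\newblock \emph{SIAM Journal on Computing}, 50(1), 2021.

\bibitem[de~Rezende et~al.(2020)]{dmnprv2020}
S.~F. de~Rezende, O.~Meir, J.~Nordstr\"om, T.~Pitassi, R.~Robere, and M.~Vinyals.
\newblock Lifting with simple gadgets and applications to circuit and proof complexity.
\newblock In \emph{FOCS}, 2020.

\bibitem[G{\"o}{\"o}s et~al.(2016)]{glmwz2016}
M.~G\"o\"os, S.~Lovett, R.~Meka, T.~Watson, and D.~Zuckerman.
\newblock Rectangles are nonnegative juntas.
\newblock \emph{SIAM Journal on Computing}, 45(5), 2016.

\bibitem[G{\"o}{\"o}s and Pitassi(2018)]{gp2018}
M.~G\"o\"os and T.~Pitassi.
\newblock Communication lower bounds via critical block sensitivity.
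\newblock \emph{SIAM Journal on Computing}, 47(5), 2018.

\bibitem[G{\"o}{\"o}s et~al.(2018)]{gpw2018}
M.~G\"o\"os, T.~Pitassi, and T.~Watson.
\newblock Deterministic communication vs.\ partition number.
\newblock \emph{SIAM Journal on Computing}, 47(6), 2018.

\bibitem[Iyer(2025)]{iyer2025}
S.~Iyer.
\newblock Lifting for arbitrary gadgets.
\newblock arXiv:2503.24351, 2025.

\bibitem[Karchmer and Wigderson(1990)]{kw1990}
M.~Karchmer and A.~Wigderson.
\newblock Monotone circuits for connectivity require super-logarithmic depth.
\newblock \emph{SIAM Journal on Discrete Mathematics}, 3(2), 1990.

\bibitem[Lovett et~al.(2022)]{lmmpz2022}
S.~Lovett, R.~Meka, I.~Mertz, T.~Pitassi, and J.~Zhang.
\newblock Lifting with sunflowers.
\newblock In \emph{ITCS}, 2022.

\bibitem[Pabbaraju(2026)]{pabbaraju2026}
C.~Pabbaraju.
\newblock Optimal unambiguous DNFs and Alon-Saks-Seymour.
\newblock arXiv:2608.02533, 2026.

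\bibitem[Pitassi and Robere(2017)]{pr2017}
T.~Pitassi and R.~Robere.
\newblock Strongly exponential lower bounds for monotone computation.
\newblock In \emph{STOC}, 2017.

\bibitem[Raz and McKenzie(1999)]{rm1999}
R.~Raz and P.~McKenzie.
\newblock Separation of the monotone NC hierarchy.
\newblock \emph{Combinatorica}, 19(3), 1999.

\bibitem[Sherstov(2011)]{sherstov2011}
A.~A. Sherstov.
\newblock The pattern matrix method.
\newblock \emph{SIAM Journal on Computing}, 40(6), 2011.

\bibitem[Wu et~al.(2017)]{wyy2017}
X.~Wu, P.~Yao, and H.~Yuen.
\newblock Raz-McKenzie simulation with the inner product gadget.
\newblock ECCC TR17-010, 2017.

\bibitem[Zhang(2009)]{zhang2009}
S.~Zhang.
\newblock On the tightness of the Buhrman-Cleve-Wigderson simulation.
\newblock In \emph{ISAAC}, 2009.

\end{thebibliography}

\appendix

\section{Proofs of the Corollaries}
\label{sec:applications}

\begin{proof}[Proof of Corollary~\ref{cor:transfer}]
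The bound on $\Dcc(h)$ is Theorem~\ref{thm:lifting} with $\eps=1$.

Let $k=\deg(f)$. The multilinear polynomial of $f$ has integer coefficients, so its Fourier coefficients are integer multiples of $2^{-k}$. By Parseval's identity, at most $4^k$ of them are nonzero. The matrix $(-1)^{\IND_m}$ has $m$ rows, so a character on at most $k$ variables lifts to a matrix of rank at most $m^k$. Hence $\rank(h)\le(4m)^k$.

Now let $k=\UC_1(f)$. The terms of an unambiguous DNF of width $k$ are disjoint subcubes of measure at least $2^{-k}$, so there are at most $2^k$ of them. The inputs of $h$ that satisfy a given term split into at most $m^k$ rectangles, according to Alice's pointers on the variables of that term. Hence $\Par_1(h)\le(2m)^k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:monotone}]
We use the standard reduction, which goes back to \citet{rm1999}. Let $m=\lceil\log^3n\rceil$. Introduce a variable for each pair $(Q,\alpha)$, where $Q$ is a clause of $\varphi$ and $\alpha$ assigns a pointer $\alpha_i\in[m]$ to each variable $i$ of $Q$. There are at most $Mm^k$ such pairs.

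For an input $x$ of Alice, let $u^x$ be the string that is $1$ at $(Q,\alpha)$ exactly when $\alpha$ agrees with $x$. For an input $y$ of Bob, let $v^y$ be the string that is $0$ at $(Q,\alpha)$ exactly when the bits $y_{i,\alpha_i}$ falsify $Q$. A coordinate where $u^x$ is $1$ and $v^y$ is $0$ names a clause falsified by $(y_{1,x_1},\dots,y_{n,x_n})$. Such a coordinate always exists, because $\varphi$ is unsatisfiable.

Define the monotone function $F$ by $F(u)=1$ if and only if $u\ge u^x$ coordinatewise for some $x$. Then $F(u^x)=1$ and $F(v^y)=0$ for all $x$ and $y$. By \citet{kw1990}, a fan-in-two monotone circuit of depth $c$ for $F$ gives a protocol of cost $c$ which, on inputs $u\in F^{-1}(1)$ and $v\in F^{-1}(0)$, finds a coordinate where $u$ is $1$ and $v$ is $0$. Running it on $(u^x,v^y)$ solves $S_\varphi\circ\IND_m^n$. Theorem~\ref{thm:lifting} now gives $c=\Omega(\Ddt(S_\varphi)\log\log n)$.
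\end{proof}

\end{document}
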